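\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amsthm, amssymb, mathrsfs, times, enumitem}
\usepackage[all]{xy}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\KMW}{K^{MW}}
\newcommand{\ff}{\mathrm{f}}
\newcommand{\sli}{\mathrm{s}}
\newcommand{\Loc}{\mathrm{L}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sZ}{\mathscr{Z}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem{conjintro}[thmintro]{Conjecture}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf A four-cell complex and the image of the Suslin--Hurewicz map}}
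\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Asok, Fasel and Williams that the Suslin--Hurewicz map from Quillen K-theory to Milnor K-theory in degree $5$ has image the multiples of $24$. We regard this map as a Chern class and evaluate it on a motivic complex with four cells. The only homotopy group of a motivic sphere that we need is the first non-vanishing one. The argument works in every characteristic, and it also proves Suslin's conjecture in degree $6$.
\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
This note gives a direct proof of the degree $5$ case of a conjecture of Suslin comparing Quillen and Milnor K-theory. We start with the statement. Let $A$ be a local ring with infinite residue field. By \cite[Theorem 3.4]{Suslin} and \cite[Theorem 3.25]{NS}, the integral homology of the general linear groups of $A$ has the following properties:
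\begin{itemize}[noitemsep,topsep=1pt]
\item[(i)] the map $H_n(BGL_n(A)) \to H_n(BGL(A))$ is bijective;
\item[(ii)] sending $\{a_1,\ldots,a_n\}$ to the class $a_1 \times \cdots \times a_n$ coming from the diagonal torus identifies $K^M_n(A)$ with the cokernel of $H_n(BGL_{n-1}(A)) \to H_n(BGL_n(A))$.
\end{itemize}
The Hurewicz map of $BGL(A)^+$ therefore gives a natural homomorphism
\[
\varphi_n : K^Q_n(A) \longrightarrow H_n(BGL(A)) \cong H_n(BGL_n(A)) \longrightarrow K^M_n(A),
\]
called the {\em Suslin--Hurewicz map}. Its composite with the product map $K^M_n(A) \to K^Q_n(A)$ is multiplication by $\pm (n-1)!$; see \cite[\S 4]{Suslin} and \cite[\S 4]{NS}.

\begin{conjintro}[{\cite[p.~370]{Suslin}}]
If $F$ is an infinite field, then $\varphi_n(K^Q_n(F)) = (n-1)!\,K^M_n(F)$.
\end{conjintro}

For $n = 3$, Suslin proved this equivalent to the degree $3$ case of Milnor's conjecture on quadratic forms \cite[Proposition 4.5]{Suslin}, which is now a theorem. Asok, Fasel and Williams \cite{AFW} settled $n = 5$ for essentially smooth local algebras over infinite fields of characteristic other than $2$ and $3$. R\"ondigs \cite{Rondigs} then treated $n = 4$. We reprove the main theorem of \cite{AFW}, without the assumption on the characteristic.

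\begin{thmintro}[See Theorem~\ref{thm:five}]
\label{thmintro:five}
Let $A$ be a regular local ring containing an infinite field, for example an essentially smooth local algebra over such a field. Then $\varphi_5 : K^Q_5(A) \to K^M_5(A)$ has image $24K^M_5(A)$.
\end{thmintro}

The proof in \cite{AFW} locates the cokernel of $\varphi_5$ in the fourth $\aone$-homotopy sheaf of $(\PP^1)^{\wedge 3}$ and then computes that sheaf. This requires the second non-vanishing homotopy sheaf of ${\mathbb A}^3 \setminus 0$, Hermitian K-theory, the simplicial EHP sequence, real and \'etale realization, and the determination of the first motivic stable stem by R\"ondigs, Spitzweck and {\O}stv{\ae}r \cite{RSO}. We use none of these, and we do not compute that sheaf. Our main inputs are general theorems that also lie behind \cite{RSO}: the norm residue theorem, Milnor's conjecture on quadratic forms, the slice filtration of K-theory, and Morel's results on $\aone$-connectivity and the first non-vanishing homotopy sheaves of spheres.

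In Section~\ref{s:chern} we reduce to a field $F$ and identify $\varphi_5$ with the Chern class $c_5$. What must be shown is that $c_5$ vanishes modulo $m$ for $m = 3$ and $m = 8$. With coefficients in $\Z/m$, the group $K^Q_5$ has pieces of weights $3$, $4$ and $5$, and the last consists of symbols. In Section~\ref{s:complex} we account for the other two pieces by a complex $\sX$ with four cells. One of the cells is attached by the Hopf map $\eta$, and on $\sX$ the class $c_5$ is $12$ times the class of this cell. The attaching map, together with Milnor's conjecture, supplies the remaining factor of $2$.

Smashing $\sX$ with $\PP^1$ gives one more case. It appears to be new; the account in \cite[Remark 3.3.14]{LY} lists degrees $3$, $4$ and $5$ as known.

\begin{thmintro}[See Theorem~\ref{thm:six}]
For $A$ as in Theorem~\ref{thmintro:five}, the map $\varphi_6$ has image $120K^M_6(A)$.
\end{thmintro}

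\begin{remintro}
Several ideas below come from earlier work. The use of $\PP^2$, the cone of $\eta$, in connection with Suslin's conjecture is due to R\"ondigs \cite{Rondigs}, whose argument draws on \cite{RSO}. The role of quadratic forms goes back to Suslin's analysis of degree $3$. The description of $\varphi_n$ as a Chern class is not new (compare \cite[\S 4]{NS}). Generating K-theory with finite coefficients from symbols and Bott elements is a familiar technique; see, e.g., \cite{Kahn}. The obstruction $\{-1,-1,-1\}$ that enters the construction of $\sX$ is known from the K-theory of real number fields \cite{RW}. Finally, evaluating characteristic classes on small cell complexes is the method behind the $e$-invariant of Adams \cite{Adams}.
\end{remintro}

\subsubsection*{Preliminaries/Notation}
Motivic spaces (always pointed) and $\PP^1$-spectra are defined over a perfect field $k$, and $F$ is an infinite field containing $k$. We omit $\Sigma^\infty$ from the notation. For a space or spectrum $\sZ$, let $\Loc\sZ(F)$ be the sections over $F$ of a motivic fibrant replacement, formed as a colimit over the smooth $k$-subalgebras of $F$. With $M^i_r = S^{i-1} \cup_r e^i$ the usual Moore space, we put
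\[
\pi_i(\sZ) := \pi_i(\Loc\sZ(F)), \qquad \pi_i(\sZ;\Z/r) := [M^i_r,\Loc\sZ(F)].
\]
Thus {\em homotopy groups are evaluated at $F$} unless we say otherwise. For $i \geq 3$ there is a natural exact sequence
\begin{equation}
\label{eq:uct}
0 \longrightarrow \pi_i(\sZ)/r \longrightarrow \pi_i(\sZ;\Z/r) \longrightarrow {}_r\pi_{i-1}(\sZ) \longrightarrow 0,
\end{equation}
where the left subscript denotes $r$-torsion. Motivic cohomology is written $H^{i,q}$ or $H^i(-,\Z(q))$. For a field it vanishes when $i > q$ and is Milnor K-theory when $i = q$ \cite[Theorems 3.6 and 5.1]{MVW}.

Put $T = \PP^1 \simeq S^1 \wedge \gm$ and let $T^q$ be its $q$-th smash power. On $\PP^2$ we have the classes $\lambda = [{\mathcal O}(1)] - 1$ and $h = c_1({\mathcal O}(1))$. Their restrictions to $T$ are called $b$ and $\sigma$. The class $h^2$ is pulled back from $\sigma^2$ along $\PP^2 \to \PP^2/\PP^1 \simeq T^2$.

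\section{The Suslin--Hurewicz map as a Chern class}
\label{s:chern}
In this section we turn Suslin's conjecture into a vanishing statement for a Chern class over a field. We also record the one formula for Chern classes that we need.

\subsection{Reduction to fields}

\begin{lem}
\label{lem:reduction}
Fix $n \geq 1$. For a prime $\ell$ dividing $(n-1)!$, let $m$ be the largest power of $\ell$ dividing $(n-1)!$. Assume that
\[
\varphi_n(K^Q_n(F)) \subset mK^M_n(F)
\]
for every such $\ell$ and every infinite field $F$ containing a primitive $\ell$-th root of unity. Then $\varphi_n(K^Q_n(A)) = (n-1)!\,K^M_n(A)$ for every regular local ring $A$ containing an infinite field.
\end{lem}

\begin{proof}
The image contains $(n-1)!\,K^M_n(A)$, so it suffices to show that $\varphi_n$ vanishes modulo each $m$. Let $F$ be the fraction field of $A$. The map $K^M_n(A) \to K^M_n(F)$ is universally injective \cite[Theorem 6.1]{Kerz}, and in particular injective modulo $m$. We may therefore replace $A$ by $F$.

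If $F$ has characteristic $\ell$, then $K^M_n(F) \to K^Q_n(F)/m$ is surjective by the main theorem of \cite{GL}. On its image $\varphi_n$ is divisible by $(n-1)!$, so we are done. Otherwise $[F(\mu_\ell):F]$ is prime to $\ell$, so the transfer shows that $K^M_n(F)/m \to K^M_n(F(\mu_\ell))/m$ is injective, and the assumption applies.
\end{proof}

\subsection{Chern classes}
The space $\Z \times BGL$ represents algebraic K-theory \cite[\S 4]{MV}; in particular $\Loc BGL(F) \simeq BGL(F)^+$. The universal Chern class is a map $c_n : BGL \to K(\Z(n),2n)$. For $n \geq 3$ it induces compatible homomorphisms
\[
c_n : K^Q_n(F) \longrightarrow K^M_n(F), \qquad c_n : K^Q_n(F;\Z/r) \longrightarrow K^M_n(F)/r.
\]

\begin{lem}
\label{lem:comparison}
On $K^Q_n(F)$ we have $c_n = \pm\varphi_n$.
\end{lem}

\begin{proof}
The space $\Loc K(\Z(n),2n)(F)$ is $(n-1)$-connected, with $\pi_n = H_n = K^M_n(F)$. By naturality of the Hurewicz map, $c_n$ is the Hurewicz map of $BGL(F)^+$ followed by the induced map on homology $\gamma : H_n(BGL(F)) \to K^M_n(F)$.

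The class $c_n$ restricts to zero on $BGL_{n-1}$, so $\gamma$ kills the image of $H_n(BGL_{n-1}(F))$. On $B\gm^{\times n}$ it restricts to the product of the first Chern classes of the factors. Hence $\gamma(a_1 \times \cdots \times a_n) = \pm\{a_1,\ldots,a_n\}$, with a sign depending only on $n$. By properties (i) and (ii) in the introduction, these two facts determine $\gamma$ and prove the claim.
\end{proof}

\begin{lem}
\label{lem:product}
Let $\sZ$ be a simplicial suspension, let $z \in \widetilde{K}_0(\sZ)$ and let $n \geq 2$. In $\widetilde{H}^{2n,n}(\sZ \wedge \PP^2)$ we have
\[
c_n(z\lambda) = -(n-1)\,c_{n-1}(z)\,h + \binom{n-1}{2}\,c_{n-2}(z)\,h^2.
\]
Consequently $c_n(zb) = -(n-1)c_{n-1}(z)\sigma$ on $\sZ \wedge T$, and $c_n(b^n) = (-1)^{n-1}(n-1)!\,\sigma^n$ on $T^n$.
\end{lem}

\begin{proof}
We may compute on $\sZ \times \PP^2$. The class $z$ has rank $0$, so the total Chern class of $z \cdot [{\mathcal O}(1)]$ is $\sum_{i \geq 0} c_i(z)(1+h)^{-i}$; this identity holds on $BGL \times \PP^2$ by the splitting principle. Products of reduced classes vanish on a suspension. Dividing by $c(z)$ thus gives
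\[
c(z\lambda) = 1 + \sum_{i \geq 1} c_i(z)\bigl((1+h)^{-i} - 1\bigr).
\]
Since $h^3 = 0$, this is the first formula. The others follow by restriction to $T$ and induction on $n$.
\end{proof}

\section{A four-cell complex and Suslin's conjecture}
\label{s:complex}
In view of the previous section, we fix $(\ell,m) = (2,8)$ or $(3,3)$ and assume that $F$ contains a primitive $\ell$-th root of unity $\zeta$. We take $k$ to be the field generated by $\zeta$ over the prime field, and we abbreviate $M^i_m$ to $M^i$. Our aim is to show that $c_5$ vanishes on $K^Q_5(F;\Z/m)$. Proposition~\ref{prop:generation} gives generators for this group, and Proposition~\ref{prop:chern} computes $c_5$ on them.

\subsection{Review of some foundational results}

\subsubsection*{Spheres}
We use the following results of Morel \cite[Theorems 6.38, 6.40, 6.61 and 7.13]{Morel}.
\begin{enumerate}[noitemsep,topsep=1pt]
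\item[(A)] If $\sZ$ is built from cells $S^a \wedge \gm^{\wedge j}$ with $a \geq d \geq 2$, then $\pi_i(\sZ) = 0$ for $i < d$, and the simplicial suspension $\pi_i(\sZ) \to \pi_{i+1}(\Sigma\sZ)$ is bijective for $i \leq 2d-2$. In this range the homotopy groups are therefore those of $S^1$-spectra. In particular, cofiber sequences of such spaces give long exact sequences in this range, with or without coefficients.
\item[(B)] For $a \geq 2$ and $j \geq 1$, the group $\pi_a(S^a \wedge \gm^{\wedge j})$ is the Milnor--Witt K-group $\KMW_j(F)$. The symbol $[x_1]\cdots[x_j]$ is the suspension of the point $(x_1,\ldots,x_j)$. Suspensions of the Hopf map ${\mathbb A}^2 \setminus 0 \to \PP^1$, whose cone is $\PP^2$, induce multiplication by $\eta$.
\item[(C)] The class $h$ induces an isomorphism $\pi_1(\PP^2) \cong F^\times$.
\end{enumerate}
Write $u \mapsto \bar{u}$ for the projection $\KMW_*(F) \to \KMW_*(F)/\eta = K^M_*(F)$. The class $\sigma^q$ induces this projection on $\pi_q(T^q)$, as one checks on symbols. Such identifications may change by a unit of $\KMW_0(k)$ when smash factors are reordered. Units act by $\pm 1$ on Milnor K-theory and preserve ideals, so they will not affect the argument.

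\subsubsection*{The slice filtration}
Let $\ff_q$ be the $q$-th effective cover of the K-theory spectrum $\mathrm{KGL}$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item[(D)] There are cofiber sequences $\ff_{q+1} \to \ff_q \to \sli_q$ with $\sli_q = T^q \wedge \mathrm{H}\Z$, so that
\[
\pi_i(\sli_q;\Z/r) = H^{2q-i}(F,\Z/r(q)).
\]
Moreover $\pi_i(\ff_0) = K^Q_i(F)$, and $\pi_i(\ff_q) = 0$ for $i < q$ \cite{Levine}. The filtration is multiplicative and induces the cup product on slices \cite[\S 6.2]{GRSO}.
\end{enumerate}
It follows that $\pi_q(\ff_q) = \pi_q(\sli_q) = K^M_q(F)$. Since $\PP^2$ has cells $T$ and $T^2$, the class $\lambda$ lifts uniquely to $\ff_1$. Its image in $\sli_1$ is $h$. Likewise $b^q$ is a map $T^q \to \ff_q$ with image $\sigma^q$ in $\sli_q$. For $q \geq 2$ it therefore induces the surjection $u \mapsto \bar{u}$ on $\pi_q$.

\subsubsection*{Fields}
\begin{enumerate}[noitemsep,topsep=1pt]
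\item[(E)] If $r$ is invertible in $F$ and $i \leq q$, then $H^i(F,\Z/r(q)) \cong H^i_{\text{\'et}}(F,\mu_r^{\otimes q})$ \cite{Voevodsky}. In particular this group vanishes for $i < 0$. If $\mu_r^{\otimes j}$ has a generator defined over $F$, then multiplication by it is an isomorphism $K^M_i(F)/r \to H^i(F,\Z/r(i+j))$.
\item[(F)] Let $E$ be a field of characteristic not $2$, and let $I(E)$ be the fundamental ideal of its Witt ring $W(E)$. Milnor's map $K^M_n(E)/2 \to I^n(E)/I^{n+1}(E)$ is bijective \cite[Theorem 4.1]{OVV}. The kernel of $K^M_n(E)/2 \to K^M_n(E(\sqrt{a}))/2$ consists of the multiples of $\{a\}$, by (E) and the exact sequence in Galois cohomology of a quadratic extension \cite{Arason}.
\item[(G)] For $q \geq 3$, the group $K^M_q$ is zero for a finite field, and is $(\Z/2)^{r_1}$, detected by signs, for a number field with $r_1$ real places \cite{BT}. For our field $k$, the only elements of $K^M_q(k)$ are therefore $0$ and $\{-1\}^q$.
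\end{enumerate}

\subsection{Generators for K-theory in degree $5$}

\subsubsection*{Weight four}
Put $\sP = T^3 \wedge \PP^2$ and consider the map $b^3\lambda : \sP \to \ff_4$.

\begin{lem}
\label{lem:weightfour}
The map $\pi_4(\sP) \to \pi_4(\ff_4)$ is bijective, and the map $\pi_5(\sP;\Z/m) \to \pi_5(\sli_4;\Z/m)$ is surjective.
\end{lem}

\begin{proof}
The space $\sP$ is the cone of $\eta : S^4 \wedge \gm^{\wedge 5} \to T^4$. By (A) and (B),
\[
\pi_4(\sP) = \KMW_4(F)/\eta\KMW_5(F) = K^M_4(F).
\]
The restriction of $b^3\lambda$ to $T^4$ is $b^4$, and the first claim follows.

Let $D$ be the cokernel of $\pi_5(\sP) \to \pi_5(\sli_4)$. Since $\pi_4(\sP) \to \pi_4(\sli_4)$ is bijective, the snake lemma applied to \eqref{eq:uct} shows that the cokernel of $\pi_5(\sP;\Z/r) \to \pi_5(\sli_4;\Z/r)$ is $D/r$ for every $r$. If $D/\ell = 0$ then $D/m = 0$. It is thus enough to prove surjectivity with coefficients in $\Z/\ell$.

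By (C), the root of unity $\zeta$ is an element of order $\ell$ in $\pi_1(\PP^2)$, so it extends to a map $\beta : M^2_\ell \to \PP^2$. The class $\beta^*h \in H^0(F,\Z/\ell(1)) = \mu_\ell$ has Bockstein $\zeta$, and hence is a generator. For $x_1,x_2,x_3 \in F^\times$, the element $[x_1][x_2][x_3] \wedge \beta$ of $\pi_5(\sP;\Z/\ell)$ maps to
\[
\pm\{x_1,x_2,x_3\} \cdot \beta^*h \in H^3(F,\Z/\ell(4)) = \pi_5(\sli_4;\Z/\ell).
\]
These classes generate by (E).
\end{proof}

\subsubsection*{Weight three}
Every unit of $\Z/m$ has square $1$, so $\mu_m^{\otimes 2}$ has a generator $\theta \in H^0(k,\Z/m(2))$. We regard it as a map $\theta : M^4 \to \sli_2$. This map need not lift to $\ff_2$. The obstruction is the composite $M^3 \to \Sigma^{-1}\sli_2 \to \ff_3$. It is an element of $\pi_3(\ff_3;\Z/m)$ evaluated at $k$, that is, of $K^M_3(k)/m$. By (G) it is the class of $\{\epsilon\}^3$ for some $\epsilon \in \{1,-1\}$, and we do not need to know which. In other words, the obstruction is $b^3 \circ \delta$, where
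\[
\delta : M^3 \longrightarrow S^3 \xrightarrow{\;[\epsilon]^3\;} T^3
\]
and the first arrow collapses the bottom cell.

Let $\sY$ be the cone of $\delta$. It is a simplicial suspension, because $\delta$ is one. Our description of the obstruction yields a map $y$ and a morphism of exact triangles of spectra over $k$:
\begin{equation}
\label{eq:triangles}
\vcenter{\xymatrix{
T^3 \ar[r] \ar[d]^{b^3} & \sY \ar[r] \ar[d]^{y} & M^4 \ar[r] \ar[d]^{\theta} & \Sigma T^3 \ar[d] \\
\ff_3 \ar[r] & \ff_2 \ar[r] & \sli_2 \ar[r] & \Sigma\ff_3.
}}
\end{equation}

\subsubsection*{The complex}
Define
\[
\sX := (T^3 \wedge \PP^2) \cup_{T^4} (\sY \wedge T) \ \subset\ \sY \wedge \PP^2,
\]
and let $\xi : \sX \to \ff_3$ be the restriction of $y\lambda$. Equivalently, $\sX$ is the cone of
\begin{equation}
\label{eq:attaching}
(\eta,\ \delta \wedge T) : (S^4 \wedge \gm^{\wedge 5}) \vee (M^3 \wedge T) \longrightarrow T^4.
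\end{equation}
Its cells are $T^4$, $T^5$, $S^3 \wedge T$ and $S^4 \wedge T$, so (A) applies with $d = 4$. We have $\sX/\sP = M^4 \wedge T$, and we write $p : \sX \to T^5$ for the map that collapses $\sY \wedge T$.

\begin{prop}
\label{prop:generation}
Both of the maps
\[
\pi_5(\sX;\Z/m) \oplus \pi_5(T^5;\Z/m) \xrightarrow{\;(\xi,\,b^5)\;} \pi_5(\ff_3;\Z/m) \longrightarrow K^Q_5(F;\Z/m)
\]
are surjective.
\end{prop}

\begin{proof}
For $0 \leq q \leq 2$ we have $\pi_5(\sli_q;\Z/m) = H^{2q-5}(F,\Z/m(q)) = 0$ by (E). Hence the second map is surjective.

Multiplying \eqref{eq:triangles} by $\lambda$ and restricting to $\sX$ gives a commutative diagram with exact rows:
\[
\xymatrix@C=1.5em{
\pi_5(\sP;\Z/m) \ar[r] \ar[d] & \pi_5(\sX;\Z/m) \ar[r] \ar[d]^{\xi} & \pi_5(M^4 \wedge T;\Z/m) \ar[r] \ar[d]^{\theta\sigma} & \pi_4(\sP;\Z/m) \ar[d] \\
\pi_5(\ff_4;\Z/m) \ar[r] & \pi_5(\ff_3;\Z/m) \ar[r] & \pi_5(\sli_3;\Z/m) \ar[r] & \pi_4(\ff_4;\Z/m).
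}
\]
The fourth vertical map is bijective, by Lemma~\ref{lem:weightfour} and because $\pi_3(\sP) = \pi_3(\ff_4) = 0$. For $x \in F^\times$, the third vertical map sends $\mathrm{id} \wedge [x] : M^4 \wedge S^1 \to M^4 \wedge T$ to $\pm\theta \cdot \{x\} \in H^1(F,\Z/m(3))$. It is therefore surjective by (E).

Now let $v \in \pi_5(\ff_3;\Z/m)$. Lift its image in $\pi_5(\sli_3;\Z/m)$ to $\pi_5(M^4 \wedge T;\Z/m)$. The boundary of the lift vanishes in $\pi_4(\ff_4;\Z/m)$, hence in $\pi_4(\sP;\Z/m)$, so the lift comes from $\sX$. After subtracting an element in the image of $\xi$, we may thus assume that $v$ comes from $\ff_4$. By Lemma~\ref{lem:weightfour}, after subtracting an element coming from $\sP \subset \sX$, we may assume that it comes from $\ff_5$. Finally, $b^5$ maps $\pi_5(T^5;\Z/m)$ onto $\pi_5(\ff_5;\Z/m) = K^M_5(F)/m$.
\end{proof}

\subsection{Divisibility of the Chern class}

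\subsubsection*{The computation}

\begin{prop}
\label{prop:chern}
In $\widetilde{H}^{10,5}(\sX)$ we have $c_5(\xi) = 12\,p^*\sigma^5$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:product}, on $\sY \wedge \PP^2$ we have
\[
c_5(y\lambda) = -4\,c_4(y)\,h + 6\,c_3(y)\,h^2.
\]
Since $\widetilde{H}^{8,4}(T^3) = H^{2,1}(k) = 0$, the class $c_4(y)$ comes from $\widetilde{H}^{8,4}(M^4) = K^M_4(k)/m$. This group is killed by $2$ according to (G), so the first term vanishes.

The second term is pulled back from the class $6c_3(y)\sigma^2$ on $\sY \wedge T^2$. The composite $\sX \to \sY \wedge \PP^2 \to \sY \wedge T^2$ is $p$ followed by the inclusion of $T^3 \wedge T^2$. On $T^3$, the class $c_3(y)$ restricts to $c_3(b^3) = 2\sigma^3$. This gives the formula.
\end{proof}

The last factor of $2$ comes from quadratic forms.

\begin{lem}
\label{lem:witt}
Suppose $F$ has characteristic not $2$. If $u \in \KMW_n(F)$ and $\eta u$ lies in the two-sided ideal of $\KMW_*(F)$ generated by $2$ and $[-1]$, then $2\bar{u} \in 4K^M_n(F)$.
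\end{lem}

\begin{proof}
Put $E = F(\sqrt{-1})$. The ring homomorphism $\KMW_*(F) \to W(E)$ given by $[x] \mapsto \langle x \rangle - 1$ and $\eta \mapsto 1$ kills $2$ and $[-1]$. It therefore kills $\eta u$, and hence $u$. Modulo $I^{n+1}(E)$, the image of $u$ is the image of $\bar{u}$ under Milnor's map. By (F), the class $\bar{u}$ vanishes in $K^M_n(E)/2$, and so
\[
\bar{u} \in \{-1\}K^M_{n-1}(F) + 2K^M_n(F).
\]
As $2\{-1\} = 0$, the claim follows.
\end{proof}

\subsubsection*{Suslin's conjecture in degrees $5$ and $6$}

\begin{thm}
\label{thm:five}
If $A$ is a regular local ring containing an infinite field, then $\varphi_5(K^Q_5(A)) = 24K^M_5(A)$.
\end{thm}

\begin{proof}
By Lemmas~\ref{lem:reduction} and \ref{lem:comparison}, it suffices to show that $c_5 : K^Q_5(F;\Z/m) \to K^M_5(F)/m$ is zero, for $F$ and $m$ as fixed in this section. We check this on the generators of Proposition~\ref{prop:generation}. It holds for those coming from $T^5$, because $c_5(b^5) = 24\sigma^5$.

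Let $x \in \pi_5(\sX;\Z/m)$, and choose $u \in \KMW_5(F)$ representing $p_*x \in \pi_5(T^5;\Z/m) = \KMW_5(F)/m$. By Proposition~\ref{prop:chern},
\[
c_5(\xi_*x) = \pm 12\,\bar{u} \quad \text{in } K^M_5(F)/m.
\]
This settles $m = 3$.

Let $m = 8$. The image of $x$ in
\[
\pi_5(\sX/T^4;\Z/8) = \pi_5(T^5;\Z/8) \oplus \pi_5(M^4 \wedge T;\Z/8)
\]
has first component $p_*x$, and its boundary in $\pi_4(T^4;\Z/8) = \KMW_4(F)/8$ is zero. The boundary map is induced by \eqref{eq:attaching}. On the first summand it is multiplication by $\eta$. On the second it factors through
\[
[\epsilon]^3 : \pi_4(S^3 \wedge T;\Z/8) = \KMW_1(F)/8 \longrightarrow \KMW_4(F)/8.
\]
Since $[1] = 0$, for either value of $\epsilon$ we obtain
\[
\eta u \in [-1]^3\KMW_1(F) + 8\KMW_4(F).
\]
Lemma~\ref{lem:witt} now gives $12\bar{u} \in 24K^M_5(F)$, so $c_5(\xi_*x) = 0$.
\end{proof}

\begin{thm}
\label{thm:six}
If $A$ is a regular local ring containing an infinite field, then $\varphi_6(K^Q_6(A)) = 120K^M_6(A)$.
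\end{thm}

\begin{proof}
We must show that $c_6$ vanishes modulo $m$ on $K^Q_6(F)$, where we now also allow $(\ell,m) = (5,5)$. In that case $\theta$ exists because $\zeta \in k$. So $\sX$ and $\xi$ are defined as before, and Proposition~\ref{prop:chern} holds.

First, the image of an element $v \in K^Q_6(F)$ in $K^Q_6(F;\Z/m)$ lifts to $\pi_6(\ff_4;\Z/m)$. Indeed, by (D) and (E) the obstruction lies in $\pi_6(\ff_0/\ff_4;\Z/m) = H^0_{\text{\'et}}(F,\mu_m^{\otimes 3})$. The element $v$ is defined over a finitely generated extension $F'$ of $k$. Its obstructions modulo all powers of $\ell$ form an element of $\varprojlim_j H^0_{\text{\'et}}(F',\mu_{\ell^j}^{\otimes 3})$. This group is zero because the $\ell$-adic cyclotomic character of $F'$ has infinite image.

Next, smash $\sP$ and $\sX$ with $T$ and multiply the maps out of them by $b$. The proofs of Lemma~\ref{lem:weightfour} and of the first surjectivity in Proposition~\ref{prop:generation} go through with homotopy degrees and slice indices raised by one, and with one more entry in each symbol. They show that $\pi_6(\ff_4;\Z/m)$ is generated by the images of $\pi_6(\sX \wedge T;\Z/m)$ and $\pi_6(T^6;\Z/m)$.

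The map \eqref{eq:attaching} is a simplicial suspension, hence so is $\sX$. Lemma~\ref{lem:product} and Proposition~\ref{prop:chern} give
\[
c_6(b^6) = -120\,\sigma^6, \qquad c_6(\xi b) = -60\,(p \wedge T)^*\sigma^6.
\]
This settles $m = 3$ and $m = 5$. For $m = 8$, let $u \in \KMW_6(F)$ represent the image under $p \wedge T$ of an element of $\pi_6(\sX \wedge T;\Z/8)$. As in the previous proof, $\eta u \in [-1]^3\KMW_2(F) + 8\KMW_5(F)$. By Lemma~\ref{lem:witt}, $60\bar{u} \in 120K^M_6(F)$.
\end{proof}

\begin{footnotesize}
\begin{thebibliography}{GRS{\O}12}
\raggedright

\bibitem[Ada66]{Adams} J.~F. Adams. On the groups $J(X)$. IV. {\em Topology}, 5:21--71, 1966.

\bibitem[AFW20]{AFW} A.~Asok, J.~Fasel, and B.~Williams. Motivic spheres and the image of the Suslin--Hurewicz map. {\em Invent. Math.}, 219:39--73, 2020. arXiv:1804.05030.

\bibitem[Ara75]{Arason} J.~Kr. Arason. Cohomologische Invarianten quadratischer Formen. {\em J. Algebra}, 36:448--491, 1975.

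\bibitem[BT73]{BT} H.~Bass and J.~Tate. The Milnor ring of a global field. In {\em Algebraic K-theory II}, Lecture Notes in Math. 342, pages 349--446. Springer, 1973.

\bibitem[GL00]{GL} T.~Geisser and M.~Levine. The K-theory of fields in characteristic $p$. {\em Invent. Math.}, 139:459--493, 2000.

\bibitem[GRS{\O}12]{GRSO} J.~J. Guti\'errez, O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r. Motivic slices and coloured operads. {\em J. Topol.}, 5:727--755, 2012.

\bibitem[Kah02]{Kahn} B.~Kahn. K-theory of semi-local rings with finite coefficients and \'etale cohomology. {\em K-Theory}, 25:99--138, 2002.

\bibitem[Ker09]{Kerz} M.~Kerz. The Gersten conjecture for Milnor K-theory. {\em Invent. Math.}, 175:1--33, 2009.

\bibitem[Lev08]{Levine} M.~Levine. The homotopy coniveau tower. {\em J. Topol.}, 1:217--267, 2008.

\bibitem[LY26]{LY} H.~Liu and F.~Yang. Adjacent non-stable layers in the $\aone$-homotopy of the special linear tower. Preprint, arXiv:2608.02510, 2026.

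\bibitem[Mor12]{Morel} F.~Morel. {\em $\aone$-algebraic topology over a field}. Lecture Notes in Math. 2052. Springer, 2012.

\bibitem[MV99]{MV} F.~Morel and V.~Voevodsky. $\aone$-homotopy theory of schemes. {\em Publ. Math. IH\'ES}, 90:45--143, 1999.

\bibitem[MVW06]{MVW} C.~Mazza, V.~Voevodsky, and C.~Weibel. {\em Lecture notes on motivic cohomology}. Clay Math. Monogr. 2. Amer. Math. Soc., 2006.

\bibitem[NS90]{NS} Yu.~P. Nesterenko and A.~A. Suslin. Homology of the full linear group over a local ring, and Milnor's K-theory. {\em Math. USSR-Izv.}, 34:121--145, 1990.

\bibitem[OVV07]{OVV} D.~Orlov, A.~Vishik, and V.~Voevodsky. An exact sequence for $K^M_*/2$ with applications to quadratic forms. {\em Ann. of Math.}, 165:1--13, 2007.

\bibitem[R\"on23]{Rondigs} O.~R\"ondigs. Endomorphisms of the projective plane and the image of the Suslin--Hurewicz map. {\em Invent. Math.}, 232:1161--1194, 2023. arXiv:2103.11831.

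\bibitem[RS{\O}19]{RSO} O.~R\"ondigs, M.~Spitzweck, and P.~A. {\O}stv{\ae}r. The first stable homotopy groups of motivic spheres. {\em Ann. of Math.}, 189:1--74, 2019.

\bibitem[RW00]{RW} J.~Rognes and C.~Weibel. Two-primary algebraic K-theory of rings of integers in number fields. {\em J. Amer. Math. Soc.}, 13:1--54, 2000.

\bibitem[Sus84]{Suslin} A.~A. Suslin. Homology of $GL_n$, characteristic classes and Milnor K-theory. In {\em Algebraic K-theory, number theory, geometry and analysis}, Lecture Notes in Math. 1046, pages 357--375. Springer, 1984.

\bibitem[Voe11]{Voevodsky} V.~Voevodsky. On motivic cohomology with $\Z/l$-coefficients. {\em Ann. of Math.}, 174:401--438, 2011.

\end{thebibliography}
\end{footnotesize}
\end{document}
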